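\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Ch}{\widehat{\mathbb C}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Log}{Log}
\setlist[enumerate]{label=\textup{(\arabic*)},leftmargin=*}

\title[Multi-frequency operators with spectrum of measure zero]{Analytic multi-frequency Jacobi operators with spectrum of measure zero}
\author{Claude}
\date{Autonomous unpublished manuscript}
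\subjclass[2020]{Primary 47B36; Secondary 47A10, 30E25}
\keywords{Quasi-periodic Jacobi operator, several frequencies, Cantor spectrum, singular continuous spectrum}

\begin{document}
\begin{abstract}
For every $d\ge2$ and every Diophantine $\alpha\in\T^d$, we construct a Jacobi operator with frequency $\alpha$ and real analytic coefficients whose whole spectrum is a Cantor set of Lebesgue measure zero. The spectrum is purely singular continuous at every phase, and the labels of its open gaps generate the full frequency module.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The context}

Let $\alpha=(\alpha_1,\dots,\alpha_d)$ be such that $1,\alpha_1,\dots,\alpha_d$ are rationally independent, and let $a:\T^d\to(0,\infty)$ and $b:\T^d\to\R$ be continuous, where $\T=\R/\Z$. This paper concerns the size of the spectrum of the \emph{quasi-periodic Jacobi operator}
\begin{equation}\label{eq:J}
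 (J_xu)_n=a(x+n\alpha)u_{n-1}+b(x+n\alpha)u_n+a(x+(n+1)\alpha)u_{n+1}
\end{equation}
on $\ell^2(\Z)$. Here $x\in\T^d$ is the phase. When $a\equiv1$, this is a Schr\"odinger operator.

The spectrum $\Sigma$ of $J_x$ does not depend on $x$. Denote the density of states measure by $\nu$ and the Lyapunov exponent by $L$. The value of $E\mapsto\nu((-\infty,E])$ on a gap of $\Sigma$ is called the label of that gap. By the gap labelling theorem \cite{JM,DFZ}, every label belongs to
\[
 \Gamma_\alpha:=\Z+\alpha_1\Z+\dots+\alpha_d\Z .
\]

For $d=1$, analytic coefficients can produce a very thin spectrum. The basic example is the critical almost Mathieu operator
\begin{equation}\label{eq:AMO}
 (H_{\gamma,\theta}u)_n=u_{n-1}+2\cos(2\pi(\theta+n\gamma))u_n+u_{n+1}.
\end{equation}
Last \cite{La} and Avila and Krikorian \cite{AK} proved that its spectrum $\Sigma_\gamma$ has measure zero for each irrational $\gamma$. Jitomirskaya \cite{Ji} excluded eigenvalues at all phases. Becker, Jitomirskaya and Krasovsky \cite{BJK} obtained $\dim_H\Sigma_\gamma\le1/2$, and Qu and Wang \cite{QW} obtained a positive lower bound for almost every $\gamma$. Further one-frequency examples, with nonconstant $a$, occur in the extended Harper model; see \cite{BJK2}.

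For $d\ge2$, the known results on analytic operators give thick spectra. For small potentials and Diophantine frequencies, the reducibility theory of Eliasson \cite{El} yields absolutely continuous spectrum, so $\Sigma$ has positive measure. For large generic trigonometric polynomial potentials and most frequencies, Goldstein, Schlag and Voda \cite{GSV} showed that $\Sigma$ is an interval. In the opposite direction, Chaika, Damanik, Fillman and Gohlke \cite{CDFG} found Schr\"odinger operators with spectrum of measure zero for almost every $\alpha\in\T^2$. Their potentials come from symbolic codings and take finitely many values, so they are discontinuous.

This leaves the following question. \emph{Can an analytic operator with $d\ge2$ frequencies have spectrum of measure zero?} One has to rule out trivial examples, such as coefficients that depend on $x_1$ only. A strong way to do so is to require that the labels of the open gaps generate $\Gamma_\alpha$. We know of no such example in the literature.

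\subsection{Main result}

We answer the question positively for Jacobi operators, with any number of frequencies. Put
\[
 \beta(\alpha):=\limsup_{k\in\Z^d,\ |k|\to\infty}\frac{-\log\|k\cdot\alpha\|_\T}{|k|},
\]
where $\|\cdot\|_\T$ is the distance to $\Z$. Every Diophantine $\alpha$, and hence almost every $\alpha$, has $\beta(\alpha)=0$.

\begin{theorem}\label{thm:main}
Let $d\ge2$, assume $\beta(\alpha)<\infty$, and let $F$ be a finite subset of $\Gamma_\alpha\cap(0,1)$. There exist real analytic functions $a:\T^d\to(0,\infty)$ and $b:\T^d\to\R$ such that:
\begin{enumerate}
\item $\Sigma$ is a Cantor set of Lebesgue measure zero, and $\dim_H\Sigma\le1/2$.
\item $J_x$ has purely singular continuous spectrum for every $x\in\T^d$.
\item $L=0$ on $\Sigma$.
\item Every element of $F$ is the label of an open gap.
\end{enumerate}
For almost every $\alpha$, these operators also satisfy $\dim_H\Sigma\ge c_0$, where $c_0>0$ is an absolute constant.
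\end{theorem}

By (4), all $d$ frequencies can be made visible in the spectrum.

\begin{corollary}\label{cor:main}
Suppose that $F$ contains the fractional parts of $\alpha_1,\dots,\alpha_d$. Then the labels of the open gaps generate $\Gamma_\alpha$, and the map $x\mapsto J_x$ is injective on $\T^d$. Moreover, no family \eqref{eq:J} with continuous coefficients and fewer than $d$ frequencies has the same density of states.
\end{corollary}

\begin{remark}
(i) The construction does not allow us to prescribe $a$. The question is therefore not settled here for Schr\"odinger operators.

(ii) Our spectra consist of finitely many analytic images of one-frequency spectra; see Lemma~\ref{lem:decomp}. We do not know whether there is an analytic example of measure zero in which every open interval meeting $\Sigma$ contains gaps whose labels generate $\Gamma_\alpha$.
\end{remark}

Here is an outline of the proof. The set $F$ divides $[0,1]$ into intervals of lengths $\omega_1,\dots,\omega_N$. We cut $N$ discs out of the Riemann sphere. Into the $j$th hole we sew a large disc from the energy plane of \eqref{eq:AMO} with $\gamma=1/\omega_j$. The Floquet solutions of these $N$ operators define a vector bundle on the new sphere, and the positivity of their spectral measures forces this bundle to be trivial. Its trivialization gives $a$ and $b$. Because each $\omega_j$ lies in $\Gamma_\alpha$, these functions are defined on the given torus $\T^d$, and no additional frequency appears.

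The closest earlier construction is the pull-back of a Jacobi operator by a polynomial. It goes back to Bellissard, Bessis and Moussa \cite{BBM} and Geronimo and Van Assche \cite{GV}, and was developed by Peherstorfer, Volberg and Yuditskii \cite{PVY}. There all the pieces are copies of one operator and have equal weights, so no rationally independent frequency is gained. Our sewing is conformal surgery in the spirit of Douady and Hubbard \cite{DH}, and our phase variables are those of finite-gap theory \cite[Chapter~9]{Te}. We read the recurrence coefficients from a Riemann--Hilbert problem as Fokas, Its and Kitaev do \cite{FIK}. Proving solvability of such a problem by positivity is the vanishing lemma method; see Zhou \cite{Zh}.

A holomorphic function is called \emph{real} if it commutes with complex conjugation. We write
\[
 \Lambda(t):=\diag(t,t^{-1}),\qquad
 \sigma:=\begin{pmatrix}0&1\\1&0\end{pmatrix},
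\]
and note that $\Lambda(t)\sigma\Lambda(t)=\sigma$.

\section{Proof of Theorem~\ref{thm:main}}

\subsection{Known properties of the critical almost Mathieu operator}

Let $L_\gamma$ be the Lyapunov exponent of \eqref{eq:AMO}. We use the following results.

\begin{proposition}\label{prop:AMO}
Let $\gamma$ be irrational.
\begin{enumerate}
\item \textup{\cite{La,AK,BJK}} $\Sigma_\gamma\subset[-4,4]$ is a Cantor set of measure zero, and $\dim_H\Sigma_\gamma\le1/2$.
\item \textup{\cite{Ji}} For every $\theta\in\T$, the operator $H_{\gamma,\theta}$ has no eigenvalues.
\item \textup{\cite{BJ}} $L_\gamma=0$ on $\Sigma_\gamma$.
\item \textup{\cite[Theorem~1.1]{QW}} There is an absolute constant $c_0>0$ such that $\dim_H\Sigma_\gamma\ge c_0$ for almost every $\gamma$.
\end{enumerate}
\end{proposition}

\subsection{Proof of Theorem~\ref{thm:main}}

The only rational elements of $\Gamma_\alpha$ are the integers. Hence every $\omega\in\Gamma_\alpha\cap(0,1)$ is irrational, and so is $1/\omega$. The main step is the following decomposition.

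\begin{lemma}\label{lem:decomp}
Assume $\beta(\alpha)<\infty$. Let $\omega_1,\dots,\omega_N\in\Gamma_\alpha\cap(0,1)$ have sum $1$, and put $\gamma_j:=1/\omega_j$. There exist real analytic functions $a>0$ and $b$ on $\T^d$, and real analytic maps $\Psi_j:[-4,4]\to\R$ with
\[
 \Psi_j'>0\quad(1\le j\le N),\qquad \Psi_j(4)<\Psi_{j+1}(-4)\quad(1\le j<N),
\]
such that the following hold.
\begin{enumerate}
\item For each $x\in\T^d$ there are $\theta_1,\dots,\theta_N\in\T$ such that $J_x$ is unitarily equivalent to
$\bigoplus_{j=1}^N\Psi_j(H_{\gamma_j,\theta_j})$.
\item $L\circ\Psi_j=\omega_jL_{\gamma_j}$ on $[-4,4]$, and $\nu(\Psi_j([-4,4]))=\omega_j$.
\end{enumerate}
\end{lemma}

Lemma~\ref{lem:decomp} is proved in Section~\ref{sec:decomp}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $F$ is nonempty. Write $F=\{t_1<\dots<t_{N-1}\}$, put $t_0=0$ and $t_N=1$, and apply Lemma~\ref{lem:decomp} with $\omega_j=t_j-t_{j-1}$. Then
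\[
 \Sigma=\bigcup_{j=1}^N\Psi_j(\Sigma_{\gamma_j}).
\]
Each $\Psi_j$ is bi-Lipschitz, so (1) follows from Proposition~\ref{prop:AMO}(1). In particular, there is no absolutely continuous spectrum. Since $\Psi_j$ is injective, Proposition~\ref{prop:AMO}(2) excludes eigenvalues, which proves (2). Assertion (3) follows from Lemma~\ref{lem:decomp}(2) and Proposition~\ref{prop:AMO}(3). The interval $(\Psi_j(4),\Psi_{j+1}(-4))$ lies in a gap with label $\omega_1+\dots+\omega_j=t_j$, which proves (4).

Finally, $\gamma_1=(k\cdot\alpha+m)^{-1}$ for some $k\in\Z^d\setminus\{0\}$ and $m\in\Z$. There are countably many maps $\alpha\mapsto(k\cdot\alpha+m)^{-1}$, and each pulls null sets back to null sets. By Proposition~\ref{prop:AMO}(4), for almost every $\alpha$ and every $F$ we have $\dim_H\Sigma\ge\dim_H\Sigma_{\gamma_1}\ge c_0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The labels in $F$, together with the label $1$ of the upper unbounded gap, generate $\Gamma_\alpha$. Suppose that a family with frequency $\alpha'\in\T^{d'}$ has the same density of states. Gap labelling gives $\Gamma_\alpha\subset\Gamma_{\alpha'}$, and comparing ranks gives $d'\ge d$.

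If $J_x=J_y$, then $a$ and $b$ are invariant under translation by $y-x$, since orbits are dense. The family then descends to the quotient of $\T^d$ by the closed subgroup generated by $y-x$. By gap labelling on this quotient torus, every label $k\cdot\alpha+m$ satisfies $k\cdot(y-x)\in\Z$. The labels in $F$ now give $y=x$ in $\T^d$.
\end{proof}

\section{Proof of Lemma~\ref{lem:decomp}}\label{sec:decomp}

\subsection{Weyl solutions and the matrix spectral measure}

We recall some standard facts \cite[Chapters~1, 2 and 5]{Te}. Write $a_n=a(x+n\alpha)$. If $J_xu=Eu$, then the transfer matrix
\begin{equation}\label{eq:T}
 T(E,x):=\frac1{a(x+\alpha)}
 \begin{pmatrix}E-b(x)&-1\\a(x+\alpha)^2&0\end{pmatrix}
\end{equation}
maps the initial vector $(u_0,a_0u_{-1})^\top$ to $(u_1,a_1u_0)^\top$. Let $\mu$ be the $2\times2$ matrix spectral measure of the pair $(\delta_0,a_0\delta_{-1})$. It is real and positive semidefinite. The pair is cyclic, so $J_x$ is unitarily equivalent to multiplication by the variable on $L^2(\mu)$.

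For $E\notin\Sigma$, let $u^-$ and $u^+$ be solutions that are square summable at $-\infty$ and $+\infty$, respectively. Let $B=(Y^-,Y^+)$ be the matrix of their initial vectors, normalized by $\det B=1$. We call any such $B$ a \emph{Weyl matrix}. Then $\langle\delta_m,(E-J_x)^{-1}\delta_n\rangle=u_m^-u_n^+$ for $m\le n$. Taking $m,n\in\{-1,0\}$ gives
\begin{equation}\label{eq:Weyl}
 \tfrac12B\sigma B^\top=\tfrac12\sigma+\int\frac{d\mu(t)}{E-t}.
\end{equation}
We also use the Thouless formula
\begin{equation}\label{eq:Thouless}
 L(E)=\int\log|E-t|\,d\nu(t)-\int_{\T^d}\log a\,dx\qquad(E\in\C).
\end{equation}

All of this applies to $H_{\gamma,\theta}$. Its transfer matrix is
\[
 S(z,\theta):=\begin{pmatrix}z-2\cos2\pi\theta&-1\\1&0\end{pmatrix}.
\]
At large energies it has Weyl matrices of Floquet type.

\begin{lemma}\label{lem:Floquet}
Let $\gamma$ be irrational with $\beta(\gamma)<\infty$. For all sufficiently large $R>4$, there is a real univalent function $\zeta$ on $\{|z|>R\}$ with $|\zeta|>1$ and $\zeta(z)=z+O(1)$, and a real holomorphic map
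\[
 B:\{|z|>R\}\times\{|\operatorname{Im}\theta|<1\}\to\mathrm{SL}_2(\C),
\]
of period $1$ in $\theta$, such that
\begin{equation}\label{eq:Floquet}
 S(z,\theta)B(z,\theta)=B(z,\theta+\gamma)\Lambda(\zeta(z)).
\end{equation}
\end{lemma}

The proof is given in Section~\ref{sec:Floquet}. By \eqref{eq:Floquet}, $B(z,\theta)$ is a Weyl matrix of $H_{\gamma,\theta}$ for real $\theta$, and $L_\gamma(z)=\log|\zeta(z)|$.

\subsection{The energy sphere}

Write
\[
 \omega_j=k_j\cdot\alpha+m_j,\qquad k_j\in\Z^d\setminus\{0\},\quad m_j\in\Z.
\]
By rational independence, $\sum_jk_j=0$ and $\sum_jm_j=1$. For $n\ne0$, let $l$ be the integer nearest to $n\gamma_j$. Since $\gamma_j>1$, we have $0<|l|\le2\gamma_j|n|$ and
\[
 \|n\gamma_j\|_\T=\gamma_j|n-l\omega_j|\ge\|lk_j\cdot\alpha\|_\T.
\]
Thus $\beta(\gamma_j)<\infty$. Let $\zeta_j$ and $B_j$ be given by Lemma~\ref{lem:Floquet} for $\gamma_j$, with a common $R$.

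\begin{lemma}\label{lem:sphere}
There exist a number $\tau>0$ and a cover of $\Ch$ by a domain $\Omega\ni\infty$ and pairwise disjoint bounded simply connected domains $D_1,\dots,D_N$, all symmetric about $\R$. There also exist real univalent maps
\[
 \xi:\Omega\to\Ch\setminus\{1,\dots,N\},\qquad \Phi_j:D_j\to\C,
\]
with $\xi(E)=E+O(1)$ at infinity, such that the following hold.
\begin{enumerate}
\item $V_j:=\Phi_j(D_j)$ contains $\{|z|\le R\}$. The sets $D_j\cap\R$ are intervals, ordered from left to right, and $\Phi_j'>0$ on $D_j\cap\R$.
\item $A_j:=\Omega\cap D_j$ is an annulus on which $|\Phi_j|>R$ and $|\xi-j|<1/2$. It contains an analytic Jordan curve $C_j$ that surrounds $D_j\setminus\Omega$.
\item For $i\ne j$, put $\ell_{ij}:=\Log\bigl(\sgn(j-i)(\xi-i)\bigr)$ on $A_j$, with the principal branch. Then
\begin{equation}\label{eq:match}
 \zeta_j\circ\Phi_j=(\xi-j)\exp\Bigl(\frac\tau{\omega_j}+\sum_{i\ne j}\frac{\omega_i}{\omega_j}\ell_{ij}\Bigr)\qquad\text{on }A_j.
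\end{equation}
\end{enumerate}
\end{lemma}

The proof is given in Section~\ref{sec:sphere}. We orient each $C_j$ positively and set $\Psi_j:=\Phi_j^{-1}$. By (1), the restrictions of these maps to $[-4,4]$ have the monotonicity and ordering required in Lemma~\ref{lem:decomp}.

\subsection{A factorization problem}

For $s\in\R^N$ and $q\in\Z^N$, define
\[
 h_j(s):=\exp\Bigl(-\frac{\tau s_j}{\omega_j}+\sum_{i\ne j}\Bigl(s_i-\frac{s_j\omega_i}{\omega_j}\Bigr)\ell_{ij}\Bigr),
 \qquad
 \chi_q:=\prod_{i=1}^N(\xi-i)^{q_i}.
\]
These are real holomorphic functions without zeros, on $A_j$ and on $\Omega\setminus\{\infty\}$ respectively. Put $\omega=(\omega_1,\dots,\omega_N)$ and $m=(m_1,\dots,m_N)$. The definition and \eqref{eq:match} give
\begin{equation}\label{eq:h}
 h_j(s+s')=h_j(s)h_j(s'),\qquad h_j(\omega)=e^{-\tau},\qquad
 h_j(q)=\pm\chi_q\,(\zeta_j\circ\Phi_j)^{-q_j},
\end{equation}
where the sign depends only on $j$ and $q$.

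For $x\in\R^d$, set $s_j(x):=k_j\cdot x$ and $\theta_j(x):=-\gamma_js_j(x)$. Define
\begin{equation}\label{eq:v}
 v_j(x):=B_j(\Phi_j,\theta_j(x))\,\Lambda\bigl(h_j(s(x))\bigr).
\end{equation}
This is a real holomorphic map from $A_j$ to $\mathrm{SL}_2(\C)$. Here and below we often omit the variable $E$.

We need the behaviour of $v_j$ under translations. Let $y=n\alpha+e$ with $n\in\Z$ and $e\in\Z^d$, and put $q:=nm-s(e)\in\Z^N$. Then $\sum_jq_j=n$, and
\[
 s(x+y)=s(x)+n\omega-q,\qquad \theta_j(x+y)=\theta_j(x)+q_j\gamma_j-n.
\]
By \eqref{eq:Floquet} and \eqref{eq:h},
\begin{equation}\label{eq:cov}
 v_j(x+y)=P_j\,v_j(x)\,\Lambda(e^{n\tau}\chi_q)^{-1}.
\end{equation}
Up to sign, $P_j$ is the $q_j$-step transfer matrix of $H_{\gamma_j,\theta_j(x)}$ at the energy $\Phi_j(E)$. In particular, $P_j$ is holomorphic on all of $D_j$ and has determinant $1$.

Fix $x\in\R^d$. A \emph{section} is a holomorphic row vector $f:\Omega\to\C^2$ for which there are holomorphic row vectors $f_j:D_j\to\C^2$ with
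\[
 f=f_jv_j(x)\quad\text{on }A_j\qquad(1\le j\le N).
\]
Let $\mu_j$ be the matrix spectral measure of $H_{\gamma_j,\theta_j(x)}$.

\begin{lemma}\label{lem:Cauchy}
For any two sections $f,g$ and all large $|E|$,
\begin{equation}\label{eq:Cauchy}
 \tfrac12(f\sigma g^\top)(E)=\tfrac12(f\sigma g^\top)(\infty)
 +\sum_{j=1}^N\int\frac{\Psi_j'(t)\,f_j(\Psi_j(t))\,d\mu_j(t)\,g_j(\Psi_j(t))^\top}{E-\Psi_j(t)}.
\end{equation}
\end{lemma}

\begin{proof}
The function $Q:=\frac12f\sigma g^\top$ is holomorphic on $\Omega$, so
\[
 Q(E)=Q(\infty)+\sum_j\frac1{2\pi\mathrm i}\oint_{C_j}\frac{Q(E')}{E-E'}\,dE'.
\]
Since $\Lambda\sigma\Lambda=\sigma$, formulas \eqref{eq:v} and \eqref{eq:Weyl} show that on $A_j$,
\[
 Q=f_j\Bigl(\tfrac12\sigma+\int\frac{d\mu_j(t)}{\Phi_j-t}\Bigr)g_j^\top.
\]
Insert this expression and exchange the integrals. For $t\in[-4,4]$, the only singularity inside $C_j$ is the simple pole of $1/(\Phi_j-t)$ at $\Psi_j(t)$. Its residue is $\Psi_j'(t)$, which gives \eqref{eq:Cauchy}.
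\end{proof}

\begin{lemma}\label{lem:factor}
For each $x\in\R^d$, there is a unique $2\times2$ matrix function $X(x)=X(\cdot,x)$ whose rows are sections and which equals $I$ at infinity. It has the following properties.
\begin{enumerate}
\item Write $X(x)=X_j(x)v_j(x)$ on $A_j$, with $X_j(x)$ holomorphic on $D_j$. Then $X(x)$ and $X_j(x)$ are real and have determinant $1$.
\item In the expansion
\begin{equation}\label{eq:expand}
 X(E,x)=I+\frac1E\begin{pmatrix}*&p(x)\\r(x)&*\end{pmatrix}+O(E^{-2}),
\end{equation}
one has $p(x)>0$ and $r(x)>0$.
\item For each $x_0\in\R^d$, the function $X$ extends holomorphically to a neighbourhood of $(\infty,x_0)$ in $\Ch\times\C^d$. Moreover, $X(E,\cdot)$ is continuous for each $E$ outside all the curves $C_j$.
\end{enumerate}
\end{lemma}

We postpone the proof to Section~\ref{sec:factor} and first use the lemma to build the operator.

\subsection{Proof of Lemma~\ref{lem:decomp}}

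\begin{proof}
\emph{The coefficients.}
Take $n=0$ in \eqref{eq:cov}. Since $\chi_{s(e)}(\infty)=1$, the uniqueness in Lemma~\ref{lem:factor} gives
\begin{equation}\label{eq:period}
 X(x+e)=X(x)\Lambda(\chi_{s(e)})\qquad(e\in\Z^d).
\end{equation}
The last factor is diagonal and equals $I$ at infinity. Hence $p$ and $r$ are $\Z^d$-periodic.

Next put $\Xi:=e^\tau\chi_m$, so that $\Xi(E)=e^\tau E+O(1)$. On $\Omega\setminus\{\infty\}$ define
\[
 W(x):=X(x+\alpha)\Lambda(\Xi)X(x)^{-1}.
\]
By \eqref{eq:period}, $W$ is $\Z^d$-periodic in $x$. By \eqref{eq:cov} with $y=\alpha$,
\[
 W(x)=X_j(x+\alpha)P_jX_j(x)^{-1}\quad\text{on }A_j.
\]
The right side is holomorphic on $D_j$. Therefore $W(x)$ is an entire function of $E$. By \eqref{eq:expand} and Liouville's theorem,
\begin{equation}\label{eq:W}
 W(E,x)=e^\tau\begin{pmatrix}E-b(x)&-p(x)\\r(x+\alpha)&0\end{pmatrix}
\end{equation}
for some number $b(x)$. The function $b$ is real valued, periodic and real analytic by Lemma~\ref{lem:factor}. So is the positive function
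\[
 a(x):=\sqrt{p(x)r(x)}.
\]
Let $J_x$ be the operator \eqref{eq:J} with these coefficients.

Since $\det W=1$, we have $e^{2\tau}p(x)r(x+\alpha)=1$. Thus
\[
 a(x+\alpha)=e^{-\tau}\sqrt{p(x+\alpha)/p(x)}.
\]
Comparing \eqref{eq:T} with \eqref{eq:W} gives $T(x)=\Lambda(p(x+\alpha)^{-1/2})W(x)\Lambda(p(x)^{1/2})$. So the matrix $\widehat B(x):=\Lambda(p(x)^{-1/2})X(x)$ satisfies
\begin{equation}\label{eq:Bhat}
 T(E,x)\widehat B(E,x)=\widehat B(E,x+\alpha)\Lambda(\Xi(E)).
\end{equation}

\emph{The Weyl solutions.}
Define a harmonic function on $\Omega\setminus\{\infty\}$ by
\[
 G:=\tau+\sum_{i=1}^N\omega_i\log|\xi-i|.
\]
Fix $E$ with $|E|$ large, so that $G(E)>0$. By \eqref{eq:period}, the norms of the two columns of
\[
 \widehat B(E,x)\,\Lambda\Bigl(\prod_i|\xi(E)-i|^{s_i(x)}\Bigr)^{-1}
\]
are periodic in $x$. They are continuous and positive, hence bounded above and away from zero.

By \eqref{eq:Bhat}, the $n$-step transfer matrix maps $\widehat B(x)$ to $\widehat B(x+n\alpha)\Lambda(\Xi)^n$. Since $s(x+n\alpha)=s(x)+n(\omega-m)$, the columns of this matrix have norms comparable to $e^{nG(E)}$ and $e^{-nG(E)}$, uniformly in $n\in\Z$. Consequently, for large $|E|$, the matrix $\widehat B(E,x)$ is a Weyl matrix of $J_x$, and $L(E)=G(E)$.

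\emph{Proof of (1).}
Let $\mu$ be the matrix spectral measure of $J_x$. Apply \eqref{eq:Weyl} to $\widehat B$, and Lemma~\ref{lem:Cauchy} to the rows of $X$. For large $|E|$ we obtain
\[
 \int\frac{d\mu(t)}{E-t}=\sum_{j=1}^N\int\frac{K_j(t)\,d\mu_j(t)\,K_j(t)^\top}{E-\Psi_j(t)},
\]
where
\[
 K_j(t):=\sqrt{\Psi_j'(t)}\,\Lambda(p(x)^{-1/2})X_j(\Psi_j(t),x).
\]
A compactly supported measure on $\R$ is determined by its moments. Hence $\mu$ is the sum over $j$ of the images of $K_j\mu_jK_j^\top$ under $\Psi_j$. These images have disjoint supports, and each $K_j$ is real, continuous and invertible on $[-4,4]$. Acting on row vectors, the map
\[
 \varphi\longmapsto\bigl((\varphi\circ\Psi_j)K_j\bigr)_{j=1}^N
\]
is therefore unitary from $L^2(\mu)$ onto $\bigoplus_jL^2(\mu_j)$. It carries multiplication by the variable to multiplication by $\Psi_j$ on the $j$th summand. This proves (1).

\emph{Proof of (2).}
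By (1), $\Sigma\subset\bigcup_j\Psi_j([-4,4])$, and this set does not meet $\Omega$. Thus $L$ and $G$ are both harmonic on the connected set $\Omega\setminus\{\infty\}$. They agree for large $|E|$, so they agree throughout. By \eqref{eq:match},
\[
 L=\omega_j\log|\zeta_j\circ\Phi_j|=\omega_jL_{\gamma_j}\circ\Phi_j\quad\text{on }A_j.
\]
The functions $L$ and $\omega_jL_{\gamma_j}\circ\Phi_j$ are harmonic on the connected set $D_j\setminus\Psi_j([-4,4])$, so they agree there. They are subharmonic on $D_j$ and equal almost everywhere, hence equal everywhere on $D_j$. Taking Riesz measures and using \eqref{eq:Thouless} for both operators, we get $\nu(D_j)=\omega_j$. This proves (2).
\end{proof}

\section{Proof of Lemma~\ref{lem:factor}}\label{sec:factor}

\subsection{A positivity property}

Fix $x\in\R^d$. The following lemma gives both the solvability of the factorization problem and the positivity of $p$ and $r$.

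\begin{lemma}\label{lem:positive}
Let $f=(f^1,f^2)$ be a real section that is not identically zero. Then the coefficient of $1/E$ in the expansion of $f^1f^2$ at infinity is strictly positive.
\end{lemma}

\begin{proof}
We have $f^1f^2=\frac12f\sigma f^\top$. Put $\phi_j:=f_j\circ\Psi_j$, a real holomorphic row vector on $V_j$. By Lemma~\ref{lem:Cauchy}, the coefficient in question equals
\[
 \sum_{j=1}^N\int\Psi_j'(t)\,\phi_j(t)\,d\mu_j(t)\,\phi_j(t)^\top.
\]
Every term is nonnegative. Suppose that the $j$th term is zero. Since $\mu_j$ is positive semidefinite, the vector measure $\phi_j\,d\mu_j$ vanishes. Therefore
\[
 \phi_j(z)\int\frac{d\mu_j(t)}{z-t}=\int\frac{\phi_j(z)-\phi_j(t)}{z-t}\,d\mu_j(t),
\]
and the right side is holomorphic on $V_j$.

Write $B=B_j(\cdot,\theta_j(x))=(Y^-,Y^+)$. By \eqref{eq:Weyl}, the vector $\phi_jB\sigma B^\top$ extends holomorphically from $\Phi_j(A_j)$ to $V_j$. Moreover,
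\[
 B\sigma B^\top=Y^-(Y^+)^\top+Y^+(Y^-)^\top,\qquad
 Y^-(Y^+)^\top-Y^+(Y^-)^\top=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\]
Hence both $(\phi_jY^-)(Y^+)^\top$ and $(\phi_jY^+)(Y^-)^\top$ extend holomorphically to $V_j$.

Assume $\phi_jY^-\not\equiv0$. Then the ratio of the entries of $Y^+$ extends meromorphically to $V_j$. This ratio is
\[
 \frac{u_0^+}{u_{-1}^+}=\langle\delta_0,(z-H^+)^{-1}\delta_0\rangle,
\]
where $H^+$ is the restriction of $H_{\gamma_j,\theta_j(x)}$ to the sites $n\ge0$. It is also holomorphic on $\Ch\setminus[-4,4]$, so it is a rational function. The spectral measure of $\delta_0$ for $H^+$ then has finite support. This is impossible, because $\delta_0$ is cyclic in an infinite-dimensional space.

Thus $\phi_jY^-\equiv0$. The same argument on the sites $n\le-1$ gives $\phi_jY^+\equiv0$. So $f$ vanishes on $A_j$, and hence on $\Omega$, a contradiction.
\end{proof}

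\subsection{Proof of Lemma~\ref{lem:factor}}

\begin{proof}
\emph{Existence and uniqueness.}
The cover $\{\Omega,D_1,\dots,D_N\}$ has no triple intersections. Hence the $v_j(x)$ are the transition functions of a holomorphic vector bundle of rank two on $\Ch$ with trivial determinant. Its global sections are the sections defined above. By the Birkhoff--Grothendieck theorem \cite{Gr}, such a bundle is isomorphic to $\mathcal O(k)\oplus\mathcal O(-k)$ for some $k\ge0$.

If $k\ge1$, there is a nonzero section vanishing at infinity. The space of such sections is invariant under $f\mapsto\overline{f(\bar E)}$, so it contains a nonzero real section. For this section $f^1f^2=O(E^{-2})$, contrary to Lemma~\ref{lem:positive}. Thus the bundle is trivial. Evaluation at infinity is then a bijection from the space of sections onto $\C^2$, so $X$ exists and is unique.

\emph{Proof of (1) and (2).}
Uniqueness shows that $X$ is real, and then so are the $X_j$. The functions $\det X$ and $\det X_j$ agree on $A_j$. They form a holomorphic function on $\Ch$, which must equal $1$. Lemma~\ref{lem:positive}, applied to the two rows of $X$, gives $p>0$ and $r>0$.

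\emph{Proof of (3).}
Fix $x_0\in\R^d$. For $x\in\C^d$ near $x_0$, define a function on $C:=\bigcup_jC_j$ by
\[
 w(x):=X_j(x_0)v_j(x)X(x_0)^{-1}\quad\text{on }C_j.
\]
The map $x\mapsto w(x)$ is holomorphic with values in the H\"older space of exponent $1/2$ on $C$, and $w(x_0)=I$. Let
\[
 \mathcal Cg(E):=\frac1{2\pi\mathrm i}\oint_C\frac{g(E')}{E'-E}\,dE'.
\]
Its boundary value operators $\mathcal C_{\rm in}$ and $\mathcal C_{\rm out}$ are bounded on that space, and $\mathcal C_{\rm in}-\mathcal C_{\rm out}$ is the identity. For $x$ near $x_0$, the equation
\[
 g=I+\mathcal C_{\rm in}\bigl(g(I-w(x))\bigr)
\]
is solved by a Neumann series, and $g$ is holomorphic in $x$.

Put $Z:=I+\mathcal C(g(I-w(x)))$. Then $Z_{\rm out}=Z_{\rm in}w(x)$ and $Z(\infty)=I$. Consider $ZX(x_0)$ outside $C$ and $ZX_j(x_0)$ inside $C_j$. Their boundary values on $C_j$ satisfy
\[
 Z_{\rm out}X(x_0)=Z_{\rm in}X_j(x_0)v_j(x).
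\]
By this relation and Morera's theorem, they continue holomorphically to $\Omega$ and $D_j$, respectively. For real $x$, uniqueness gives $X(x)=ZX(x_0)$ outside $C$. This proves (3).
\end{proof}

\section{Proof of Lemma~\ref{lem:Floquet}}\label{sec:Floquet}

We first find the two invariant directions, and then make the multiplier independent of $\theta$.

\begin{proof}
Choose $c,\kappa>0$ such that $\|n\gamma\|_\T\ge ce^{-\kappa|n|}$ for $n\ne0$. Put $h:=2+\kappa/(2\pi)$ and $U(\theta):=2\cos2\pi\theta$. Let $\|\cdot\|$ be the supremum norm on bounded holomorphic $1$-periodic functions in the strip $|\operatorname{Im}\theta|<h$. Take $R\ge4(\|U\|+1)$.

If $|z|>R$ and $\|g\|\le1$, then $|z-U-g|\ge\frac34|z|\ge9$ on the strip. By the contraction principle, the equations
\[
 g_-(\theta+\gamma)=\frac1{z-U(\theta)-g_-(\theta)},\qquad
 g_+(\theta)=\frac1{z-U(\theta)-g_+(\theta+\gamma)}
\]
have unique solutions in the closed unit ball. These are real and holomorphic in $(z,\theta)$, and $\|g_\pm\|\le1/9$. With $\lambda:=z-U-g_-$, we have
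\begin{equation}\label{eq:directions}
\begin{aligned}
 S(z,\theta)\binom1{g_-(\theta)}&=\lambda(\theta)\binom1{g_-(\theta+\gamma)},\\
 S(z,\theta)\binom{g_+(\theta)}1&=g_+(\theta)\binom{g_+(\theta+\gamma)}1.
\end{aligned}
\end{equation}

Since $\|\lambda/z-1\|\le1/4$, we may expand
\[
 \Log(\lambda/z)=\sum_{n\in\Z}c_n(z)e^{2\pi\mathrm in\theta},
 \qquad |c_n(z)|\le C|z|^{-1}e^{-2\pi h|n|}.
\]
Define
\[
 \zeta(z):=ze^{c_0(z)},\qquad
 \varphi(z,\theta):=\sum_{n\ne0}\frac{c_n(z)e^{2\pi\mathrm in\theta}}{e^{2\pi\mathrm in\gamma}-1}.
\]
By the choice of $h$, the series converges uniformly for $|\operatorname{Im}\theta|<1$. Both functions are real, and
\[
 \lambda(\theta)=\zeta\,e^{\varphi(\theta+\gamma)-\varphi(\theta)}.
\]
Let $B:=(Y^-,Y^+)$, where
\[
 Y^-:=e^\varphi\binom1{g_-},\qquad
 Y^+:=\frac{e^{-\varphi}}{1-g_-g_+}\binom{g_+}1.
\]
Then $\det B=1$. By \eqref{eq:directions}, the matrix $B(z,\theta+\gamma)^{-1}S(z,\theta)B(z,\theta)$ is diagonal with first entry $\zeta$. Its determinant is $1$, so \eqref{eq:Floquet} holds. Finally, $\zeta(z)=z+O(1)$. For all sufficiently large $R$, the function $\zeta$ is therefore univalent and satisfies $|\zeta|>1$ on $\{|z|>R\}$.
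\end{proof}

\section{Proof of Lemma~\ref{lem:sphere}}\label{sec:sphere}

\begin{proof}
Start with a Riemann sphere with coordinate $\xi$. On $\{|\xi-j|<1/2\}$, consider
\[
 \eta_j(\xi):=(\xi-j)\exp\sum_{i\ne j}\frac{\omega_i}{\omega_j}\Log\bigl(\sgn(j-i)(\xi-i)\bigr).
\]
This function is real, with $\eta_j(j)=0$ and $\eta_j'(j)>0$. Choose $\rho$ so large that the image of each $\zeta_j$ contains $\{|w|\ge\rho\}$. Then choose $\tau$ so large that each function $w_j:=e^{\tau/\omega_j}\eta_j$ maps a symmetric neighbourhood $U_j\subset\{|\xi-j|<1/2\}$ of $j$ conformally onto $\{|w|<3\rho\}$. Put
\[
 \Omega_0:=\Ch\setminus\bigcup_j\{\xi\in U_j:|w_j(\xi)|\le\rho\},\qquad
 V_j:=\C\setminus\zeta_j^{-1}(\{|w|\ge2\rho\}).
\]
Each $V_j$ is a symmetric Jordan domain containing $\{|z|\le R\}$.

Glue $V_j$ to $\Omega_0$ by identifying $\xi\in U_j$ with $z\in V_j$ whenever $w_j(\xi)=\zeta_j(z)$ and this common value lies in $\{\rho<|w|<2\rho\}$. Each hole of $\Omega_0$ is thereby filled by a disc, attached along a collar. The result is a compact Riemann surface $\mathcal S$ of genus zero.

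Complex conjugation on the pieces defines an antiholomorphic involution of $\mathcal S$. The maps $w_j$ and $\zeta_j$ are real and univalent, and they are increasing on the real intervals where they are defined. So the fixed set of the involution is a single circle. Starting from $\xi=-\infty$, this circle passes through $V_1,\dots,V_N$ in that order. It traverses each $V_j\cap\R$ in the increasing direction.

By uniformization, there is a unique conformal map $E:\mathcal S\to\Ch$ with $E=\xi+o(1)$ as $\xi\to\infty$. By uniqueness, $E$ carries the involution to complex conjugation. It thus maps the fixed circle onto $\R\cup\{\infty\}$, and its behaviour at infinity shows that it preserves the orientation just described.

Let $\Omega$ and $D_j$ be the images of $\Omega_0$ and $V_j$ under $E$. Regard $\xi$ as a function on $\Omega$, and let $\Phi_j:D_j\to V_j$ be the coordinate $z$. The description of the fixed circle gives (1). The overlap $A_j$ is the image of the collar $\{\rho<|w_j|<2\rho\}$. Taking $C_j$ to be the image of $\{|w_j|=3\rho/2\}$ gives (2). Finally, \eqref{eq:match} is the gluing relation $\zeta_j\circ\Phi_j=w_j\circ\xi$.
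\end{proof}

\begin{thebibliography}{99}

\bibitem{AK} A.~Avila and R.~Krikorian, \emph{Reducibility or nonuniform hyperbolicity for quasiperiodic Schr\"odinger cocycles}, Ann. of Math. \textbf{164} (2006), 911--940.

\bibitem{BJK} S.~Becker, S.~Jitomirskaya and I.~Krasovsky, \emph{Critical almost Mathieu operator: hidden singularity, gap continuity, and the Hausdorff dimension of the spectrum}, arXiv:1909.04429.

\bibitem{BJK2} S.~Becker, S.~Jitomirskaya and I.~Krasovsky, \emph{Hidden singularity and fractal dimensions for extended Harper operators}, arXiv:2610.35822.

\bibitem{BBM} J.~Bellissard, D.~Bessis and P.~Moussa, \emph{Chaotic states of almost periodic Schr\"odinger operators}, Phys. Rev. Lett. \textbf{49} (1982), 701--704.

\bibitem{BJ} J.~Bourgain and S.~Jitomirskaya, \emph{Continuity of the Lyapunov exponent for quasiperiodic operators with analytic potential}, J. Stat. Phys. \textbf{108} (2002), 1203--1218.

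\bibitem{CDFG} J.~Chaika, D.~Damanik, J.~Fillman and P.~Gohlke, \emph{Zero measure spectrum for multi-frequency Schr\"odinger operators}, J. Spectr. Theory \textbf{12} (2022), 573--590.

\bibitem{DFZ} D.~Damanik, J.~Fillman and Z.~Zhang, \emph{Johnson--Schwartzman gap labelling for ergodic Jacobi matrices}, J. Spectr. Theory \textbf{13} (2023), 297--318.

\bibitem{DH} A.~Douady and J.~H. Hubbard, \emph{On the dynamics of polynomial-like mappings}, Ann. Sci. \'Ecole Norm. Sup. \textbf{18} (1985), 287--343.

\bibitem{El} L.~H. Eliasson, \emph{Floquet solutions for the 1-dimensional quasi-periodic Schr\"odinger equation}, Comm. Math. Phys. \textbf{146} (1992), 447--482.

\bibitem{FIK} A.~S. Fokas, A.~R. Its and A.~V. Kitaev, \emph{The isomonodromy approach to matrix models in 2D quantum gravity}, Comm. Math. Phys. \textbf{147} (1992), 395--430.

\bibitem{GV} J.~S. Geronimo and W.~Van Assche, \emph{Orthogonal polynomials on several intervals via a polynomial mapping}, Trans. Amer. Math. Soc. \textbf{308} (1988), 559--581.

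\bibitem{GSV} M.~Goldstein, W.~Schlag and M.~Voda, \emph{On the spectrum of multi-frequency quasiperiodic Schr\"odinger operators with large coupling}, Invent. Math. \textbf{217} (2019), 603--701.

\bibitem{Gr} A.~Grothendieck, \emph{Sur la classification des fibr\'es holomorphes sur la sph\`ere de Riemann}, Amer. J. Math. \textbf{79} (1957), 121--138.

\bibitem{Ji} S.~Jitomirskaya, \emph{On point spectrum of critical almost Mathieu operators}, Adv. Math. \textbf{392} (2021), 107997.

\bibitem{JM} R.~Johnson and J.~Moser, \emph{The rotation number for almost periodic potentials}, Comm. Math. Phys. \textbf{84} (1982), 403--438.

\bibitem{La} Y.~Last, \emph{Zero measure spectrum for the almost Mathieu operator}, Comm. Math. Phys. \textbf{164} (1994), 421--432.

\bibitem{PVY} F.~Peherstorfer, A.~Volberg and P.~Yuditskii, \emph{Limit periodic Jacobi matrices with a prescribed $p$-adic hull and a singular continuous spectrum}, Math. Res. Lett. \textbf{13} (2006), 215--230.

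\bibitem{QW} Y.~Qu and P.~Wang, \emph{Almost sure lower bound for the Hausdorff dimension of the spectrum of critical AMO}, arXiv:2611.33930.

\bibitem{Te} G.~Teschl, \emph{Jacobi operators and completely integrable nonlinear lattices}, Math. Surveys Monogr. 72, Amer. Math. Soc., 2000.

\bibitem{Zh} X.~Zhou, \emph{The Riemann--Hilbert problem and inverse scattering}, SIAM J. Math. Anal. \textbf{20} (1989), 966--986.

\end{thebibliography}
\end{document}
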